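# The Stability Threshold of 3D Stratified Plane Couette Flow is 5/9

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 3D Boussinesq system on $\mathbb T\times\mathbb R\times\mathbb T$ near the plane Couette flow $(y,0,0)$, with a stable vertical stratification of arbitrary strength. We show that the stability threshold for smooth integrable perturbations is exactly $5/9$. Perturbations of size $\nu^{5/9}$, up to a power of $|\log\nu|$, exist globally and undergo inviscid damping and enhanced dissipation. For every $\delta>0$ there are arbitrarily smooth perturbations of size $\nu^{5/9-\delta}$ for which inviscid damping fails and the $H^3$ norm becomes large. The exponent comes from a triad of internal waves which the shear carries tangentially through resonance.

## 1. Introduction

Consider the 3D Boussinesq system
$$\partial_tV+V\cdot\nabla V=-\nabla P+\nu\Delta V+\vartheta e_3,\qquad \nabla\cdot V=0,\qquad \partial_t\vartheta+V\cdot\nabla\vartheta=\nu\Delta\vartheta$$
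near the steady state $V^*=(y,0,0)$, $\vartheta^*=N^2z$, where $N>0$. The shear and the stratification are perpendicular. Write $V=V^*+U$ and $\vartheta=\vartheta^*+N\theta$, with $U=(u,v,w)$. The perturbation $F=(U,\theta)$ is defined on $\mathbb T\times\mathbb R\times\mathbb T$. With $\mathcal L=\partial_t+y\partial_x-\nu\Delta$, it solves
$$\mathcal LU+ve_1-N\theta e_3+\nabla P=-U\cdot\nabla U,\qquad \mathcal L\theta+Nw=-U\cdot\nabla\theta,\qquad\nabla\cdot U=0.\tag{1.1}$$
The transition threshold problem [14, 3] asks for the smallest exponent such that perturbations of size $\nu$ to that power remain in the linear regime.

### 1.1. Earlier work

For the 3D Navier–Stokes equations, the Sobolev threshold is at most $3/2$ by Bedrossian, Germain and Masmoudi [3], and at most $1$ by Wei and Zhang [15]. When the stratification is parallel to the shear, Coti Zelati, Del Zotto and Widmayer [7] obtained $11/12$. Chen and Zhang [6] obtained $2/3$, up to logarithms, on $\mathbb T\times\mathbb R^2$. With rotation, Li, Sun, Wang, Wei and Zhang [12] obtained $5/6$ on our domain. With both rotation and vertical stratification, Huang, Luo, Sun, Wu and Xu [9] obtained $2/3$ up to a logarithm. All these results are upper bounds.

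The nonlinear problem (1.1) was first treated by Yao [16], using the linearized potential vorticity (PV); see also [17]. For fixed $N$ he proved stability with exponent $7/6+\sqrt2/3\approx1.64$. Under additional cancellation and decay conditions on the data he obtained $1+\sqrt2/3$. He suggested that lift-up might make this flow less stable than the parallel one. He also asked whether the poor symmetrization structure of the system limits the optimal threshold. We determine that threshold.

### 1.2. Main results

Let $f_0$ be the $x$-average of $f$, let $f_{\neq}=f-f_0$, and put $\|f\|_{\mathcal H^m}=\|f(t,x+ty,y,z)\|_{H^m}$.

**Theorem 1.1 (Nonlinear stability).** *There are absolute constants $s_0,C_0$ with the following property. Let $N>0$, let $m\ge0$ be an integer, and let $\nu$ be small in terms of $N,m$. If $\nabla\cdot U_{\rm in}=0$ and*
$$\varepsilon:=\|F_{\rm in}\|_{W^{m+s_0,1}}\le\nu^{5/9}|\log\nu|^{-C_0},$$
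*then the solution of (1.1) is global, and the following estimates hold for all $t\geq0$.*

- ***Inviscid damping and enhanced dissipation.***
$$\langle t\rangle\|(u,v)_{\neq}\|_{\mathcal H^m}+\|(w,\theta)_{\neq}\|_{\mathcal H^m}\lesssim\varepsilon e^{-\nu^{1/3}t/4}.\tag{1.2}$$
- ***Zero modes and weak lift-up.***
$$\|(v,w,\theta,\partial_yu)_0\|_{H^m}\lesssim\varepsilon,\qquad\|u_0\|_{W^{m,\infty}}\lesssim\varepsilon|\log\nu|,\qquad\|u_0\|_{H^m}\lesssim\varepsilon\nu^{-1/2}.$$

**Theorem 1.2 (Nonlinear instability).** *Let $N>0$, $\delta>0$ and $s\in\mathbb N$. For all small $\nu$ there is a Schwartz datum with $\|F_{\rm in}\|_{W^{s,1}}\le\nu^{5/9-\delta}$ whose solution satisfies, at some time $t\approx\nu^{-1/3}$,*
$$\|\partial_z^mv_{\neq}(t)\|_{L^2}\ge\nu^{7/8-m/3}\qquad\text{for every }m\geq0.$$

**Remark 1.3.** Taking $m=0$ gives $\langle t\rangle\|v_{\neq}\|_{L^2}\gtrsim\nu^{13/24}$, and $13/24<5/9$. So (1.2) fails already in $L^2$, however smooth the data. Taking $m=3$ gives $\|F_{\neq}\|_{H^3}\ge\nu^{-1/8}$. The threshold is therefore exactly $5/9$, in the sense of persistence of the linear estimates used in [11]. We do not claim an order-one departure in $L^2$, or a transition to turbulence.

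**Remark 1.4.** As in [16], the data belong to an $L^1$-based Sobolev space, and the viscosity equals the thermal diffusivity. We need no cancellation condition and no lower bound on $N$. The constant $s_0$ is large, and we have not optimized it.

### 1.3. Notation

We write $\tilde f$ for the $(x,z)$-average of $f$, and $\bar f=f_0-\tilde f$. The Leray projection is $\mathbb P$, and $\omega=\nabla\times U$.

A frequency is $\xi=(k,\eta,l)$, with $R=|\xi|$ and $\varrho=|(k,\eta)|$. Its *label* is $\xi_0=(k,\eta+kt,l)$. Time derivatives are taken at fixed label, so that $\dot\eta=-k$ and $\mathcal L=\partial_t+\nu R^2$. We omit hats: $|fg|$ is the modulus of the Fourier transform of $fg$ at $\xi$. Implicit constants may depend on $N$ and on the regularity indices.

All symbols below belong to fixed semi-algebraic families. As functions of one variable, they therefore have a uniformly bounded number of intervals of monotonicity [5]. In particular, their total variation is controlled by their supremum.

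Duhamel's formula gives local existence in the weighted $L^\infty_\xi$ spaces that we use. It also propagates additional polynomial weights, so our bootstrap quantities are continuous in time.

### 1.4. Main difficulties and proof strategy

A smooth perturbation of size $\varepsilon$ is sheared into a wave of frequency $N$ whose gradient is of size $\varepsilon t$. This wave amplifies pairs of waves with wavenumber of order $t$ whose frequencies add up to $N$. The shear detunes the resonance. A transversal crossing lasts a time $t^{1/2}$, and a tangential one lasts $t^{2/3}$. Tangencies do occur, and concavity of the dispersion relation excludes anything more degenerate. The relevant parameter is thus $\varepsilon t^{5/3}$ at $t=\nu^{-1/3}$.

The main difficulty is to show that nothing worse happens when $|l|\gg\varrho$, where the wave frequency degenerates and lift-up acts. We measure waves by their action (Section 2) and use the exact nonlinear PV. We remove the vertical transport by a normal form, after which the wave coupling vanishes with the wave frequency (Section 3). Theorem 1.1 is proved in Section 4 and Theorem 1.2 in Section 5.

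Several ingredients come from earlier work.

- The reduction of the linear system to an oscillator forced by PV is from [16]. Wave action in this flow was studied by Bakas and Farrell [1].
- Normal forms go back to Shatah [13], and ours imitate isopycnal coordinates. Related normal forms appear in [6, 9]. The paper [9] also uses sublevel-set estimates and changes argument at time $\nu^{-1/3}|\log\nu|$.
- The frequency-dependent time intervals of Section 4.2 follow [10].
- The instability of sum resonances is Hasselmann's criterion [8]. For plane waves without shear, see Bianchini, Franzoi and Maspero [4].

## 2. The linear estimate

We say that $G=(U,\theta)$, with $\nabla\cdot U=0$, has *source* $S=(S_1,\dots,S_4)$ if
$$\mathcal LU+ve_1-N\theta e_3=(S_1,S_2,S_3)+\text{gradient},\qquad\mathcal L\theta+Nw=S_4 .$$
Its linearized PV is $q=\omega_3-\theta_z/N$. Put
$$\varpi=\frac{(\varrho^2+|kl|)^{1/2}}R,\qquad\beta=\frac{|k|}{R\varpi},\qquad[G]=|\theta|+\frac{|\omega_1|}R+\beta\frac{|\omega_2|}R+\frac{|\omega_3|}{\langle k,l\rangle}.$$
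Then $|k|/R\lesssim\beta\lesssim\varpi\lesssim1$. Since $\beta\le|k|/\varrho$, we have $\int_I\beta\,dt\lesssim\log(2+|I|)$ on every interval $I$. From $\Delta U=-\nabla\times\omega$, $\omega_3=i(kv-\eta u)$ and incompressibility,
$$|v|+\varpi|u|\lesssim\frac{\langle k,l\rangle}R[G],\qquad|w|\lesssim\varpi[G],\qquad|ku|\lesssim\beta\langle k,l\rangle[G].\tag{2.1}$$

The wave amplitudes are $A_\pm=\theta\pm\chi$, where $\chi=\omega_1/R$. Let $\Omega=N\eta/|(\eta,l)|$. We have $\mathcal L\omega_1=N\theta_y-w_x+\partial_yS_3-\partial_zS_2$ and $\Delta w=\partial_y\omega_1-\partial_x\omega_2$. Hence
$$(\partial_t\mp i\Omega+\nu R^2)A_\pm=S_4\pm i(\eta S_3-lS_2)/R+O(\beta[G]).\tag{2.2}$$

For $k\ne0$, define the action weight $W=\varpi^{-1/2}$. For $k=0$, $W$ will be independent of time. In both cases $|\dot W|\lesssim\beta W$. Let $E(t,s)=\exp(-\nu\int_s^tR^2)$.

**Lemma 2.1.** *At a fixed label,*
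$$W[G](t)\lesssim E(t,t_0)W[G](t_0)+\sup_{t_0\le s\le t}E(t,s)\frac{W|q|}{\langle k,l\rangle}+\int_{t_0}^tE(t,s)W\big(\beta|S_1|+|S_2|+|S_3|+|S_4|\big)ds.$$

*Proof.* After factoring out $E$, we may take $\nu=0$. For $k=0$, use (2.2) and $|\omega_3|\le|q|+|l\theta|/N$. For $k\neq0$, the time axis splits into at most three intervals, of two types.

Suppose first that $N\varrho^2\ge|kl|$. Put $o=N\varrho/R\approx\varpi$, $\mathsf y=Rw/\varrho$ and $\zeta=kv-\eta u$. Then
$$\varrho^2v=k\zeta-\eta lw,\qquad\varrho^2u=-\eta\zeta-klw,\qquad|\zeta|\le|q|+|l\theta|/N.$$
Hence $[G]\approx|\theta|+|\mathsf y|+|q|/\langle k,l\rangle$. The equations read
$$\dot\theta=-o\mathsf y+S_4,\qquad\dot{\mathsf y}=o\theta+\frac{\dot o}o\mathsf y+\frac{2k^2l}{\varrho^3R}\zeta+O(\beta|S_1|+|S_2|+|S_3|).$$
The function $b=\dot o/o^2$ satisfies $|b|\le|kl|/(N\varrho^2)\le1$, so it has bounded variation. Consider the action
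$$\mathcal A=o^{-1}\big(|\mathsf y|^2+|\theta|^2+b\operatorname{Re}\mathsf y\bar\theta\big).$$
Without the terms in $\zeta$ and $S$, one has exactly $\dot{\mathcal A}=o^{-1}\dot b\operatorname{Re}\mathsf y\bar\theta$. Moreover $\int k^2|l|\varrho^{-3}dt\lesssim1$ in this region. Gronwall's lemma gives the claim.

Suppose now that $N\varrho^2<|kl|$. Then $R\approx|l|$ and $\varpi\approx\beta\approx|k/l|^{1/2}$, and the interval has length $O(1/\varpi)$. Also $[G]\approx|\theta|+|v|+\varpi|u|$. The linear pressure is $O((|v|+|\theta|)/R)$, and $|w|\lesssim\varpi[G]$. So $\dot\theta$, $\dot v$ and $\varpi\dot u$ are $O(\varpi[G])$ plus the stated source terms. Gronwall's lemma applies again. ∎

## 3. Nonlinear estimates

### 3.1. Potential vorticity and normal forms

Let $h=-\theta/N$ and $d=-\bar u$. These approximate the vertical and horizontal displacements of the fluid:
$$\mathcal Lh=w-U\cdot\nabla h,\qquad\mathcal Ld=v_0+\overline{U\cdot\nabla u}.$$
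The perturbation of Ertel's PV is $Q=q-\omega\cdot\nabla h$. It satisfies
$$\mathcal LQ+U\cdot\nabla Q=\mathcal V:=2\nu\sum_j\partial_j\omega\cdot\nabla\partial_jh.$$
Since $\mathcal L\partial_y=\partial_y\mathcal L-\partial_x$, the function $Q^\sharp=Q+hQ_z+dQ_y$ solves
$$\begin{aligned}\mathcal LQ^\sharp={}&-(u+d)Q_x-v_{\neq}Q_y+\mathcal V+(h\partial_z+d\partial_y)(\mathcal V-U\cdot\nabla Q)\\&-(U\cdot\nabla h)Q_z+\overline{U\cdot\nabla u}\,Q_y-2\nu(\nabla h\cdot\nabla Q_z+\nabla d\cdot\nabla Q_y).\end{aligned}\tag{3.1}$$
For the velocity and the temperature we use
$$M^z=(\mathbb P(h\,\omega\times e_3),\,h\theta_z),\qquad M^y=(\mathbb P(dU_y),\,d\theta_y).$$

**Lemma 3.1.** *Let $\Delta\phi=\partial_x(h\omega_2)-\partial_y(h\omega_1)$ and $\Delta\psi=\nabla d\cdot U_y$. The source of $F+M^z$ is the sum of*
$$\big(\omega_3v-uu_x-hw_y-\phi_y,\ \ -uv_x+hw_x+\phi_x,\ \ -\omega_1v-uw_x,\ \ -(u\theta)_x-(v\theta)_y-N\phi_z\big)\tag{3.2}$$
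*and*
$$\Big(\big[h(\omega\cdot\nabla U-U\cdot\nabla\omega)-(U\cdot\nabla h)\omega-2\nu\nabla h\cdot\nabla\omega\big]\times e_3,\ -(U\cdot\nabla h)\theta_z-h(U\cdot\nabla\theta)_z-2\nu\nabla h\cdot\nabla\theta_z\Big).\tag{3.3}$$
*The source of $M^y$ is*
$$v_0F_y-dF_x+(P_y\nabla d,0)+(-\psi_y,\psi_x,0,-N\psi_z)+\overline{U\cdot\nabla u}\,F_y-d(U\cdot\nabla F)_y-2\nu\nabla d\cdot\nabla F_y.\tag{3.4}$$

*Proof.* Subtracting $\nabla\phi$ from a velocity field adds $(-\phi_y,\phi_x,0,-N\phi_z)$ to its source. This accounts for the projections, and (3.4) then follows from the product rule.

The vorticity satisfies
$$\mathcal L\omega=(N\theta_y-w_x,\,-N\theta_x-v_z,\,-w_z)+\omega\cdot\nabla U-U\cdot\nabla\omega.$$
Thus, up to (3.3), the velocity source is
$$-\omega\times U+w\,\omega\times e_3+h(-N\theta_x-v_z,\,-N\theta_y+w_x,\,0)-h\omega_1e_1-Nh\theta_ze_3.$$
The terms containing $N$ add up to $\nabla(\theta^2/2)$. The first two terms equal $-\omega\times(u,v,0)$. Subtracting $\nabla(u^2/2)$ gives the first three entries of (3.2). The last entry comes from $-U\cdot\nabla\theta+w\theta_z+\theta w_z=-(u\theta)_x-(v\theta)_y$. ∎

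### 3.2. The bootstrap setting

Fix $T$ with $\nu^{-1/3}\lesssim T\lesssim\nu^{-1/3}|\log\nu|$, and assume $\varepsilon T^{5/3}\le\log^2T$. Put
$$\mu=T^{-2/3},\quad\Lambda=R+T,\quad\mathsf q=\langle k,l\rangle^{1/2},\quad r=\nu R^2+\frac{1+\mathsf d}T,\quad\bar r=\min\{r,1\}.$$
The function $\mathsf d(\xi_0)\geq0$ vanishes except in Section 5. For $k=0$, set $W=(\langle\eta\rangle/\langle R\rangle+\mu)^{-1/2}$. For all $k$ we then have $1\lesssim W\lesssim\mathsf q$ and $WR\varpi\lesssim\Lambda$. Given a positive envelope $\mathfrak m(t,\xi_0)$, define
$$\|F\|_\xi=W([F]+\bar r|u|)+|Q|/\mathsf q,\qquad Y=\sup_{t,\xi}\|F\|_\xi/\mathfrak m.$$
The estimates of this section will be used three times, under the following hypotheses.

**(H1)** $\partial_t\log\mathfrak m\ge\mathsf d/T-\nu^{1/3}\mathbf 1_{k\ne0}$, and zero modes are estimated only for $t\le T$.

**(H2)** In each product one factor is the *main factor*, with frequency $\xi'$. The others are *coefficients*, with frequencies $\xi''$. Let $n$ be one plus the size of their labels. Up to a factor decaying like a large power of $n$, the coefficients satisfy
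$$|w|+|\theta|+|Q|+|v_0|\lesssim\varepsilon,\qquad|u_{\neq}|+|v_{\neq}|\lesssim\varepsilon/\langle t\rangle,\qquad|u_0|\lesssim\varepsilon/(|\eta|+\nu).$$
Coefficients with $k''\neq0$ occur only for $t\le T$. The envelope of the main factor, times any exponential decay of the coefficients, is $O(\mathfrak m)$.

In $M^y$ we keep only the part in which $d$ is a coefficient. This is a time-independent restriction on the labels. We set $M=M^z+M^y$ and $F^\sharp=F+M$.

We write $f\lessapprox g$ for $f\lesssim(n|\log\nu|)^Cg$, with $C$ absolute. The powers of $n$ disappear on integration over the coefficients. **In the estimates of this section the factor $Y\mathfrak m$ is suppressed.** A prime or double prime indicates evaluation at $\xi'$ or $\xi''$.

The quantities $\Lambda$, $r$ and $\mathsf q$ at $\xi$ and $\xi'$ are comparable in the sense of $\lessapprox$. A derivative on the main factor costs $\Lambda$. On a coefficient it costs $1$, except that $\partial_y$ on a non-zero mode costs $\langle t\rangle\lesssim T$. Also $\Lambda^2\lesssim T^3r$ and $\nu\Lambda^2\lessapprox r$.

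Let $\lambda$ denote $r$ plus the values of $\beta$ at the frequencies occurring in a given term. The average of $R^2$ over $[s,t]$ is at least $k^2(t-s)^2/12$, and at least $cR(t)^2$. So (H1) gives
$$\mathcal E(t,s):=E(t,s)\frac{\mathfrak m(s)}{\mathfrak m(t)}\lesssim e^{-\frac12\int_s^tr}\lesssim e^{-cr(t)(t-s)},\qquad\int^t\mathcal E\lambda\,ds\lessapprox1.\tag{3.5}$$
A term of size $\kappa\lambda$ therefore contributes $\lessapprox\kappa$ to Duhamel's formula.

Fix $\delta_0\le1/25$. Until Lemma 3.6 we work in the zone $r\le T^{\delta_0}$, where $\Lambda\lesssim T^{1.52}$. The estimates remain valid at main frequencies $\xi'$, with a further power of $n$.

No term consists only of factors $u_0$ that are undifferentiated in $y$. Each such factor can therefore be integrated in its own $\eta$ variable. Let $\mathsf u$ be the bound for a main factor $u$, after this averaging if $k'=0$. Let $\mathsf c=W/W'$.

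**Lemma 3.2.** *We have*
$$\mathsf c\lessapprox T^{1/3},\qquad\Lambda\mathsf c\lessapprox T^{1.65},\qquad\Lambda\mathsf u\lessapprox T^{5/3},\qquad\mathsf u\lessapprox T^{1/6}\mathsf q.$$
*If all coefficients are zero modes, then $\mathsf c\lessapprox1$. If no zero mode with $|\eta|\le c|l|$ is involved, then $\mathsf c\lessapprox T^{1/4}$ and $\Lambda\mathsf u\lessapprox T^{1.52}$.*

*Proof.* For $k\neq0$, $W^2\lesssim\Lambda^{1/2}$. For $k=0$, $W^2\le T^{2/3}$. Passing from $\xi$ to $\xi'$ changes $R$ and $R\varpi$ by $\lessapprox T$, so $(W')^{-2}\lessapprox W^{-2}+T/\Lambda$. Thus
$$\mathsf c^2\lessapprox1+(T/\Lambda)\max\{T^{2/3},\Lambda^{1/2}\}.$$
The entry $T^{2/3}$ arises only from zero modes with $|\eta|\ll|l|$. A zero-mode coefficient changes $\langle R\rangle$ and $\langle R\varpi\rangle$ only by powers of $n$.

If $k\ne0$, (2.1) gives $|u|\lesssim\varpi^{1/2}/(\varpi+\bar r)\le\min\{W,\bar r^{-1/2}\}$. If $k=0$, it gives $W|u|\lesssim(|\eta|/\langle l\rangle+\bar r)^{-1}$. Averaging replaces $|\eta|$ by $\langle\eta\rangle$, at the cost of a logarithm. With $\varpi_*=\min\{1,\langle\eta\rangle/\langle l\rangle\}$, we obtain
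$$\mathsf u\lessapprox\frac{(\varpi_*+\mu)^{1/2}}{\varpi_*+\bar r}\lesssim\min\big\{\bar r^{-1/2}+\mu^{1/2}/\bar r,\ \ \mathsf q+\mu^{1/2}\min\{\langle l\rangle,T\}\big\}.$$
The term $\mu^{1/2}/\bar r$ is not needed when $\varpi_*\gtrsim1$. Now use $\Lambda^2\lesssim T^3r$. ∎

Set
$$\kappa=\varepsilon T^{1.65}+\varepsilon\sup\Lambda\mathsf u+\varepsilon^2T^3\sup\mathsf c\ \lessapprox\ \varepsilon T^{5/3}.$$
In particular,
$$\varepsilon\Lambda\mathsf c\lessapprox\kappa,\qquad\varepsilon\mathsf c+\varepsilon^2\Lambda^2\mathsf c+\nu\varepsilon T\Lambda^2\mathsf c\lessapprox\kappa r,\qquad\varepsilon T\beta^{1/2}\lesssim\varepsilon T^{3/2}(r+\beta).\tag{3.6}$$

### 3.3. The non-resonant terms

We isolate the wave interaction $S^{w}=(0,0,S_3^w,S_4^w)$. It is the part of
$$\big(0,\ 0,\ -\omega_1v,\ -\partial_y[v\theta+\partial_z\Delta^{-1}(\theta\omega_1)]\big)\tag{3.7}$$
in which the coefficient is a non-zero mode of $\theta$ or $\omega_1$. In $S^w$ we replace a main factor $v$ by $-\partial_z\Delta^{-1}\omega_1$, and we take the main factor from $F^\sharp$. Its contribution to (2.2) is
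$$g_\pm=\frac\eta R\int\Big[\Big(\frac{l'R}{R'}-\frac{lR'}R\Big)\chi'\theta''-\frac{lR''}R\theta'\chi''\pm\frac{l'R''}{R'}\chi'\chi''\Big]d\xi''.\tag{3.8}$$
The symbols in the bracket are $O(R'')$, because $|\xi/R^2-\xi'/R'^2|=R''/(RR')$. The factor $\eta/R$ is the gain produced by the normal form.

**Lemma 3.3.** *The field $F^\sharp$ has source $S^w+S$, and*

(i) $W\big([M]+\bar r|M_1|+|Q-q|/\langle k,l\rangle\big)+|Q^\sharp-Q|/\mathsf q\lessapprox\kappa$;

(ii) $W(\beta|S_1|+|S_2|+|S_3|+|S_4|)\lessapprox\kappa\lambda$ *and* $W(|S|+|S^w|)\lessapprox\kappa(1+r)$;

(iii) $|\mathcal LQ^\sharp|/\mathsf q\lessapprox\kappa\lambda$.

*Proof.* By (2.1), a main factor obeys
$$W'|(v,w,\theta)|\lesssim1,\quad W'(|\omega_3|+|\eta'u|)\lesssim\langle k',l'\rangle,\quad W'|k'u|\lessapprox\Lambda\beta',\quad W'|u|\le1/\bar r'\le T.$$
Also $|k'|\lessapprox\Lambda\beta'$.

(i) We have $Q-q=-\nabla\cdot(h\omega)$ and
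$$\nabla\times(h\omega\times e_3)=\big((h\omega_1)_z,\ (h\omega_2)_z,\ -(h\omega_1)_x-(h\omega_2)_y\big).$$
So the contributions of $M^z$ and $Q-q$ are bounded by
$$W\Big(|h\theta_z|+|h\omega_1|+|h\omega_3|+\Big(\frac{R\varpi}{\langle k,l\rangle}+\bar r\Big)|h\omega_2|\Big).$$
The main factor $u_z$, with the weight $R\varpi/\langle k,l\rangle$, gives $\varepsilon WR\varpi\,\mathsf u\lesssim\varepsilon\Lambda\mathsf u$. All other terms give $\varepsilon\Lambda\mathsf c$. Since $\nabla\times(dU_y)=d\omega_y+\nabla d\times U_y$, the contribution of $M^y$ is $\lessapprox\varepsilon\Lambda$. Finally, $|Q^\sharp-Q|/\mathsf q\lessapprox\varepsilon\Lambda+\varepsilon T^{7/6}$.

(ii) We first treat the last three components, multiplied by $W$.

*Quadratic terms containing $\partial_x$.* These include $\phi_x$, the part $\partial_x\partial_z\Delta^{-1}(h\omega_2)$ of $\phi_z$, and the part $\partial_x\Delta^{-1}\omega_3$ of a main factor $v$. They are
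$$\lessapprox\varepsilon\mathsf c(1+\Lambda\beta+\Lambda\beta')\lessapprox\kappa\lambda,$$
unless the main factor is $u$ and $\partial_x$ falls on the coefficient. In that case the bound is $\varepsilon W|u|$. If $k'\ne0$, use $|u|\le|k'u|$. If $k'=0$, then $k\neq0$ and $W^2\le\Lambda\beta$. Hence
$$\varepsilon W\mathsf u\le\varepsilon\mathsf u(\Lambda/r)^{1/2}(r+\beta)\lesssim\varepsilon T\mathsf u\,\lambda.$$

*Terms with a coefficient $v$.* If $k''\ne0$, then $|v''|\lessapprox\varepsilon\beta''$, and the bound is $\varepsilon\Lambda\mathsf c\beta''$. If $k''=0$, these terms cancel against $v_0F_y$ in (3.4), because $U_y=\nabla v+(-\omega_3,0,\omega_1)$. What remains is $v\nabla v_0$ and $\theta\partial_yv_0$. These are $\lessapprox\varepsilon$, as are $\nabla\psi$ and the part of $P_y\nabla d$ that is linear in $P$.

*The remaining quadratic terms* are those of (3.7). With a zero-mode coefficient they are $\lessapprox\varepsilon$, by the symbol bound in (3.8). Otherwise they form $S^w$. The $\theta$ and $\chi$ components of $M$ have relative size $\varepsilon\Lambda\mathsf c$, so replacing $F$ by $F^\sharp$ costs $\varepsilon^2T\Lambda\mathsf c$.

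*Higher-order terms.* The cubic terms have two derivatives. Note that
$$\omega\cdot\nabla u=\omega_1u_x-w_xu_y+v_xu_z.$$
So in these three components, a term with main factor $u$ always contains a $\partial_x$. If it falls on $u$, we use the bound for $k'u$. If it falls on a coefficient, the saved factor $\Lambda$ pays for $W'|u|\le T$. All cubic terms are thus $\lessapprox\varepsilon^2\Lambda^2\mathsf c$. The viscous terms have three derivatives, at least one of them on the coefficient. They are $\lessapprox\nu\varepsilon T\Lambda^2\mathsf c$. Now apply (3.6).

In the first component, the quadratic terms are $\lessapprox\varepsilon\Lambda\mathsf c$, and so is $WS^w$. The higher-order terms obey the bounds just proved, with an extra factor $1/\bar r$ for a main factor $u$. Hence $W|S_1|\lessapprox\kappa(1+r)$, which completes (ii).

(iii) By Lemma 3.2, every main factor in (3.1) is $\lessapprox T^{1/6}\mathsf q$. We divide all bounds by $\mathsf q$.

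The cubic terms are $\lessapprox\varepsilon^2\Lambda^2T^{1/6}$, and the last bracket of (3.1) is $\lessapprox\nu\varepsilon\Lambda^2T^{7/6}$. The term $(u+d)Q_x$ gives $\varepsilon\Lambda\beta'+\varepsilon T^{1/6}$. The term $v_{\neq}Q_y$ gives $\varepsilon\Lambda\beta''$ when $Q$ is the main factor. When $v$ is the main factor, it gives $\varepsilon T\mathsf q/R'\lessapprox\varepsilon T(\beta')^{1/2}$.

The symbol of $\mathcal V$ is bounded by $2\nu|\xi'\cdot\xi''|\,|\xi'\times\xi''|$. We have $|\xi'\times\xi''|\lessapprox T\langle k,l\rangle+\Lambda$. Also, $|\xi'\cdot\xi''|$ times the main factor is $\lessapprox T\Lambda$. For a main factor $u$, this follows from the bounds on $\eta'u$ and $u$. Therefore
$$|\mathcal V|/\mathsf q\lessapprox\nu\varepsilon T\Lambda(T\Lambda^{1/2}+\Lambda)\lessapprox\varepsilon T^{3/2}r.$$
The terms $h\mathcal V_z$ and $d\mathcal V_y$ carry an extra factor $\varepsilon\Lambda$ when the main factor lies in $\mathcal V$. Otherwise they obey the cubic bound. ∎

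### 3.4. The wave interaction

Define
$$Z_\pm(t)=W(t)^{-1}\int_{t_0}^tE(t,s)e^{\pm i\int_s^t\Omega}\,Wg_\pm\,ds,\qquad\mathcal Z=\sup\frac{W|Z_\pm|}{Y\mathfrak m}.$$
By (3.8), $Wg_\pm$ is a sum of integrals in $\xi''$ of terms $aB'A''$. Here $B'=W'A_\pm(F^\sharp)(\xi')$ and $A''=A_\pm(\xi'')$, with independent signs. With $x=|\Omega|/N$, the symbol satisfies
$$|a|\lessapprox\langle s\rangle x^{1/2}/W'\lesssim T.\tag{3.9}$$
The phase of such a term is $\Phi=\pm\Omega\pm\Omega'\pm N\operatorname{sgn}\eta''$.

**Lemma 3.4.** *Fix $\xi''$ and $\sigma\geq\mu$. The contribution of a time interval $J$ to $WZ_\pm$, divided by the bound for $A''$, is*
$$\lessapprox\sup_J\frac{|a|}{|\Phi|+\sigma}+\int_J\mathcal E\frac{|a|\sigma}{|\Phi|+\sigma}ds.\tag{3.10}$$

*Proof.* By (2.2), Lemma 3.3 and (3.9), we have $|\dot B'\mp i\Omega'B'|\lessapprox\varepsilon T+\lambda\lessapprox\mu+\lambda$. For the coefficient we apply (2.2) directly to (1.1). It oscillates with frequency $\pm N\operatorname{sgn}\eta''$, up to a relative error $\lessapprox\varepsilon T+\beta''$.

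Thus $G=Ee^{\pm i\int\Omega}B'A''$ satisfies $|\dot G-i\Phi G|\lessapprox(\mu+\lambda)\mathcal E$, after normalization. Write
$$(i\Phi+\sigma)G=\dot G+\sigma G-(\dot G-i\Phi G)$$
and integrate the term $\dot G$ by parts. The variation of $a/(i\Phi+\sigma)$ is controlled by its supremum, and (3.5) controls the terms containing $\lambda$. ∎

**Lemma 3.5.** *If $\mathsf d=0$, then $\mathcal Z\lessapprox\varepsilon T^{5/3}$.*

*Proof.* Take $\sigma=\mu$. The first term in (3.10) is $\lessapprox T^{5/3}$. For the second, note that
$$(W')^{-2}\lesssim x'+\mu+\beta'+\mathbf 1_*/|l'|,$$
where $\mathbf 1_*$ is the indicator of $k'=0$, $|\eta'|\le1$, $1\le|l'|\le1/\mu$. The term $\beta'$ contributes $T^{3/2}$, as in (3.6). On the support of $\mathbf 1_*$ we have $|\partial_{\eta'}\Phi|\approx1/|l'|$. Integrating in $\eta'$, that term contributes $T^2\mu|l'|^{1/2}\le T^{5/3}$.

With $\rho=\min\{x,x'\}$, it remains to prove
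$$\int_0^T\mathcal E\,\langle s\rangle\frac{(\rho+\mu)^{1/2}\mu}{|\Phi|+\mu}ds\lessapprox T^2\mu^{1/2}=T^{5/3}.$$
This is immediate where $\rho\lesssim\mu$ or $|\Phi|\gtrsim\rho$. Since $1-|x-x'|\ge\rho$, the only remaining case is $|\Phi|=N|\Psi-1|$, with $\Psi=x+x'$.

Decompose dyadically into sets $D$ on which $\rho$ has a fixed size and $|\Psi-1|\le\varsigma$, where $\mu\le\varsigma\le\rho/10$. It suffices to show that
$$\int_D\mathcal E\langle s\rangle ds\lessapprox T^2(\varsigma/\rho)^{1/2}.\tag{3.11}$$
On $D$ we have $l,l'\neq0$. One of $x,x'$ is of size $\rho$, and the other is at a distance of size $\rho$ from $1$. At least one of $k,k'$ is non-zero. The key identity is
$$\ddot x=-3(k/l)^2x(1-x^2)^2\le0,$$
and it holds likewise for $x'$.

*Case $|l|\le CTn^3$.* If the smaller frequency has non-zero $k$, then $|\ddot\Psi|\gtrapprox\rho/T^2$. Otherwise the larger one does, and $|\ddot\Psi|\gtrapprox\rho^2/l^2$. The $y$-wavenumber of that mode is $\gtrapprox\rho^{-1/2}|l|$, and it is also $\lessapprox|l|+T\lessapprox T$. So again $|\ddot\Psi|\gtrapprox\rho/T^2$. Hence $|D|\lessapprox T(\varsigma/\rho)^{1/2}$, which gives (3.11).

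*Case $|l|>CTn^3$.* Now $p=\eta/|l|$ and $p'=\eta'/|l'|$ are close to each other, and both are near $3^{-1/2}$ or both near $-3^{-1/2}$. With $f(p)=|p|/\langle p\rangle$,
$$\dot\Psi=-\frac k{|l|}\frac{df}{dp}(p)-\frac{k'}{|l'|}\frac{df}{dp}(p').$$
If $k+k'\ne0$, then $|k+k'|\gtrsim\langle k'\rangle/n$, and $|\dot\Psi|\gtrsim1/(n|l|)$. If $k+k'=0$, then $|\dot\Psi|\gtrsim(s-Cn)/l^2$, because $p-p'=(\eta''+O(n))/|l|$. In both cases $\int_D\langle s\rangle ds\lessapprox1+\varsigma l^2$. Viscosity gives the second bound $\int\mathcal E\langle s\rangle ds\lesssim T/(\nu l^2)$. The smaller of the two is $\lessapprox T^2\varsigma^{1/2}$. ∎

### 3.5. High frequencies and conclusion

**Lemma 3.6.** *Let $H=\sup\langle r\rangle^b|F|/\mathfrak m$, where $b\ge1+6/\delta_0$ is fixed. Then $H\lesssim H_{\rm in}+TY$. Moreover, $\|F\|_\xi\lesssim T^{-1}(H_{\rm in}+Y)\mathfrak m$ wherever $r\ge T^{\delta_0}$.*

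*Proof.* Let $C_1$ be a large constant. Where $r\le C_1$, we have $|F|\lesssim TY\mathfrak m$. Where $r\ge C_1$, use (1.1) directly. The linear terms and the logarithmic derivative of $\langle r\rangle^b$ are bounded. So $\langle r\rangle^b|F|/\mathfrak m$ is damped at the rate $r/2$. Since $\langle r\rangle\lesssim n^2\langle r'\rangle$, the nonlinear term contributes $\lessapprox\varepsilon RH\le\varepsilon\nu^{-1/2}rH$, which is absorbed. The last claim follows because $\|F\|_\xi$ costs at most $R^2\lesssim T^3r$ more than $|F|$. ∎

Let $Y_{\rm in}$ be $H_{\rm in}$ plus the initial value of $Y$ computed with $\bar r$ replaced by $1$.

**Proposition 3.7.** $Y\lesssim Y_{\rm in}+|\log\nu|^C(\kappa+\mathcal Z)Y+T^{-1}Y.$

*Proof.* At a fixed label, the zone $r\le T^{\delta_0}$ is a time interval. Its left endpoint $t_0$ is either the initial time or is covered by Lemma 3.6. Parts (i) and (iii) of Lemma 3.3 give the claimed bound for $Q/\mathsf q$. Since $W\lesssim\mathsf q$, they also give it for $Wq(F^\sharp)/\langle k,l\rangle$.

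Write $Z_\pm=\theta_Z\pm\chi_Z$, and let
$$G_Z=\big((0,il,-i\eta)\chi_Z/R,\ \theta_Z\big).$$
This field is divergence free, and $[G_Z]\lesssim|Z|$. Note that $(0,-l\eta,\eta^2)/R^2=\mathbb Pe_3+O(\beta)$. So the source of $G_Z$ is $S^w$, plus $O(|Z|)$ in the first component, plus $O(\beta(|Z|+|S^w|))$. Lemma 2.1, applied to $F^\sharp-G_Z$, now gives the bound for $W[F]$.

It remains to bound $W\bar r|u|$. If $k\ne0$ and $\varpi\ge\bar r$, use (2.1). Otherwise use
$$|\mathcal Lu^\sharp|\lesssim[F^\sharp]+|S|+|S^w|$$
together with Lemma 3.3(ii) and (3.5). Here $W(t)^2\lesssim(1+r(t)(t-s))W(s)^2$, because $|k|/R\lesssim\varpi^2$. ∎

## 4. Nonlinear stability

We prove Theorem 1.1. Let $s-m$ be a large absolute constant, chosen so that $s$ is even. Let $s_0$ be larger still. Take $\delta_0=1/25$, $\mathsf d=0$ and $T=K\nu^{-1/3}|\log\nu|$, where $K$ is large in terms of $s$.

### 4.1. The interval $[0,T]$

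Take
$$\mathfrak m=\varepsilon\langle\xi_0\rangle^{-s}e^{-\nu^{1/3}t\,\mathbf 1_{k\ne0}}.$$
The main factor of a product is the one with the largest label. A bound $Y\le C$ implies (H2), by (2.1). The assumption on the data gives $Y_{\rm in}\lesssim1$. For $C_0$ large, $|\log\nu|^C\varepsilon T^{5/3}$ is small. Proposition 3.7 and Lemma 3.5 then give $Y\lesssim1$ on $[0,T]$. By (2.1), this proves the theorem on that interval.

### 4.2. Zero modes analysis for $t\geq T$

Put $s_1=s-2$, $r_0=\nu\langle R\rangle^2$, and
$$\mathfrak m_0=\varepsilon\langle R\rangle^{-s_1}e^{-\nu(t-T)\mathbf 1_{l\ne0}/2},\qquad\mathfrak m_{\neq}=\varepsilon\nu^{K/3}e^{-\nu^{1/3}t/2}.$$
In this subsection, $A_\pm$ are the amplitudes of the zero mode of $F+\mathbf 1_{R\le\nu^{-1/2}}M^z$. Define
$$\|A_\pm\|_*=\sup_I\Big(\sup_I|A_\pm|+\sup_{\tau\in\mathbb R}\Big|\int_Ie^{-i\tau s}(\partial_s\mp i\Omega)A_\pm\,ds\Big|\Big).$$
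The outer supremum is over subintervals $I$ of $[\max\{T,t-1/r_0\},t]$. The bootstrap hypotheses are
$$\|A_\pm\|_*+\frac{|Q_0|}{\langle R\rangle}+\Big(\frac{|\eta|}{\langle R\rangle}+\min\{r_0,1\}\Big)|u_0|\le C_2\mathfrak m_0,\tag{4.1}$$
$$\|F_{\neq}\|_\xi+T^{-1}\langle r\rangle^{s_1/2}|F_{\neq}|\le\mathfrak m_{\neq}.\tag{4.2}$$
At $t=T$, (4.1) holds if $C_2$ is large. At that time (4.2) holds with a large power of $\nu$ to spare, since $e^{-\nu^{1/3}T}=\nu^K$.

By (4.2), terms containing two non-zero modes are smaller than required by a large power of $\nu$. We omit them. We again take the largest frequency as the main factor, and we suppress the envelope.

Products of two modes with $l=0$ contribute nothing. So every term forcing a mode with $l=0$ decays at least like $e^{-\nu(t-T)/2}$. Modes with $l\neq0$ are damped at a rate $\gtrsim r_0$ relative to $\mathfrak m_0$. In both cases, an error of size $\kappa_0r_0$ contributes $O(\kappa_0)$.

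If $R>\nu^{-1/2}$, the nonlinearity of (1.1) is $\lessapprox\varepsilon R\le\varepsilon\nu^{-1/2}r_0$. This improves all parts of (4.1), with $Q_0$ estimated from its definition. Assume from now on that $R\le\nu^{-1/2}$.

**The waves.** By Lemma 3.1, the quadratic source for $A_\pm$ is exactly (3.7). The higher-order terms are $\lessapprox(\varepsilon^2/\nu+\varepsilon)r_0$. So are the errors made by expressing (3.7) in terms of $A_\pm$.

The time Fourier transform of $\mathbf 1_IA_\pm$ is bounded by $\|A_\pm\|_*\min\{|I|,|\tau\mp\Omega|^{-1}\}$. Convolving two such bounds, a quadratic term with symbol $a$ satisfies
$$\sup_\tau\Big|\int_Ie^{-i\tau s}\!\int aA'A''\,d\xi''ds\Big|\lessapprox\varepsilon\sup_\tau\int\frac{|a|}{|\Phi-\tau|+r_0}\,d\eta',\qquad\Phi=\pm\Omega'\pm\Omega''.\tag{4.3}$$
On the right, $l''$ is fixed and the coefficient has size $n$. If necessary, $I$ is first split into $\lessapprox1$ pieces.

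We claim that the last integral is $\lessapprox\nu^{-1/2}$. The group velocity is $c=Nl^2/R^3$, and $|\partial_{\eta'}\Phi|=|c'\pm c''|$. There are three cases.

1. Let $R'\ge Cn^3$ and $l''\ne0$. Then $|\partial_{\eta'}\Phi|\gtrapprox1$ and $|a|\lessapprox R\le\nu^{-1/2}$.

2. Let $R'\ge Cn^3$ and $l''=0$. Then $v''=0$, and (3.8) gives $|a|\lessapprox|l|/R$. The integral is
$$\lessapprox\frac{|l|}R\min\Big\{\frac{R^3}{l^2},\frac1{r_0}\Big\}\le(R/r_0)^{1/2}\le\nu^{-1/2}.$$

3. Let $R'<Cn^3$, so that all polynomial losses are allowed. Then $|a|\lessapprox|\eta|$. For $l=0$ this uses $v\omega_1=(vw)_y+\frac12(w^2-v^2)_z$. We have $|\partial_{\eta'}\Phi|\gtrapprox1$, unless $l'l''\ne0$ and the sign is minus. In that case
$$|\partial_{\eta'}\Phi|\gtrapprox|\Pi|,\qquad\Pi=|l''|^{4/3}R'^2-|l'|^{4/3}R''^2.$$
This is a polynomial of degree at most two in $\eta'$. Its discriminant is
$$4|l'l''|^{4/3}\big(\eta^2+(|l'|^{4/3}-|l''|^{4/3})(|l'|^{2/3}-|l''|^{2/3})\big)\ge4\eta^2.$$
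Hence $|\{|\Pi|\le\rho\}|\lesssim\rho/|\eta|$. Optimizing in $\rho$ gives $|\{|\Phi-\tau|\le\varsigma\}|\lessapprox(\varsigma/|\eta|)^{1/2}$, and the claim follows.

In Duhamel's formula, the factor $e^{-\nu R^2(t-s)}$ is monotone on each interval of length $1/r_0$. We may therefore integrate by parts against it and sum (4.3) over these intervals. This gives $\|A_\pm\|_*\lesssim1+|\log\nu|^C\varepsilon\nu^{-1/2}$.

**The PV and the streak.** After averaging in $\eta$, each main factor in (3.1) is $\lessapprox\langle R\rangle$. The first two terms of (3.1) vanish for zero modes. The remaining ones are $\lessapprox(\varepsilon^2/\nu+\varepsilon)r_0\langle R\rangle$. Also $|Q^\sharp-Q|\lessapprox\varepsilon\langle R\rangle^2$. This improves the bound for $Q_0$.

The identity $Q=-u_y+h_z-u_zh_y+u_yh_z$ then improves the bound for $\eta u_0$. Finally,
$$\mathcal L(u+hu_z)=-v-vu_y-hv_z-(U\cdot\nabla h)u_z-h(U\cdot\nabla u)_z-2\nu\nabla h\cdot\nabla u_z.$$
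The nonlinear terms here are $\lessapprox\varepsilon\langle R\rangle+\varepsilon^2/\nu$, and $r_0|hu_z|\lessapprox\varepsilon\langle R\rangle$. This improves the bound for $r_0u_0$. Thus (4.1) holds with $C_2/2$, if $C_2$ is large.

### 4.3. Non-zero modes analysis for $t\geq T$

We apply Section 3 to $F_{\neq}$, with envelope $\mathfrak m_{\neq}$. All zero modes are treated as coefficients, and (4.1) gives (H2). Terms with two non-zero factors are again negligible, so $S^w=0$.

We use Lemma 3.6 with $b=s_1/2$, and its product estimate needs one change. If $R''\le R/2$, then $\langle r\rangle\approx\langle r'\rangle$, and no power of $n$ is lost. If $R''>R/2\gtrsim\nu^{-1/2}$, then $\langle r\rangle^b|F_0(\xi'')|\lesssim\varepsilon\nu^{b-1}$. In that case we integrate the non-zero factor instead, at the cost of $\nu^{-3/2}$.

Proposition 3.7 now improves (4.2), since $Y_{\rm in}$ is a positive power of $\nu$. The solution is therefore global. For large $K$, (4.2) implies (1.2) for $t\ge T$. The bound (4.1) gives $|u_0|\lesssim\varepsilon\langle R\rangle^{1-s_1}/(|\eta|+\nu)$ and the other zero-mode estimates. Theorem 1.1 is proved. ∎

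## 5. Nonlinear instability

We prove Theorem 1.2. We may assume that $\delta$ is small. In this section we take $d=0$ in the normal forms.

### 5.1. A tangential resonance

Let $f(p)=|p|/\langle p\rangle$. For $p>0$, the function $\tau\mapsto f(p-\tau)+f(p-2\tau)$ is strictly concave on $[p/2,p]$, and it is less than $1$ at both endpoints. Its maximum tends to $0$ as $p\to0$. It exceeds $1$ for $p=2$, as one sees by taking $\tau=3/2$.

So there is $p_*\in(0,2)$ for which the maximum equals $1$. It is attained at an interior point $\tau_*$ and is non-degenerate. Vanishing of the derivative there implies
$$p_*-\tau_*\ne2\tau_*-p_*.\tag{5.1}$$

**Lemma 5.1.** *Let $\Psi=f(p-k\tau)+f(p-(k+1)\tau)$, where $k\in\mathbb Z$, $0\le\tau\le\tau_*$, and $p$ is close to $p_*$. Exclude a fixed neighbourhood of $\tau_*$ when $k=1$. Then $|\partial_\tau\Psi|\ge c$ wherever $|\Psi-1|\le c$.*

*Proof.* The two summands differ by at most $f(\tau_*)<1$. Where $\Psi$ is near $1$, both arguments are therefore bounded and bounded away from zero. If they have the same sign, the two terms of $\partial_\tau\Psi$ do not cancel.

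If they have opposite signs, then $k\ge1$, because $\tau<p$. Concavity of $f$ gives $\tau\ge2/\sqrt3-O(c)$. Since $k\tau<p<2$, we must have $k=1$. In that case the claim follows from strict concavity. ∎

Set
$$L=\lceil\nu^{-1/3}\rceil,\quad T=\tau_*L,\quad\eta_*=p_*L,\quad\ell=T^\delta,\quad\varepsilon=T^{-5/3}\log^2T.$$
Choose $g$ with $0\le g\le g(0)=1$ and $\hat g\in C_c^\infty(-1,1)$. Let $\mathcal LG=0$, with $G(0)=2g(y/\ell)\cos x$. Then
$$F^b=\varepsilon G\,(0,0,\cos Nt,-\sin Nt)$$
is an exact solution of (1.1), with $Q=0$. Its initial norm in $W^{s,1}$ is $O(\varepsilon\ell)$. At $k''=1$ and $t\approx T$, its amplitudes are $A_\pm''=\mp i\varepsilon e^{\mp iNt}G$.

Consider the labels $(1,\eta_*,L)$ and $(2,\eta_*,L)$ at time $T$. Their frequencies $\xi'$ and $\xi$ satisfy $\eta<0<\eta'$. By (3.8), $F^b$ couples their amplitudes $A_+$ through the two symbols
$$\frac{\eta L(R-R')(R+R'+R'')}{4R^2R'},\qquad\frac{\eta'L(R'-R)(R+R'+R'')}{4R'^2R}.$$
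By (5.1), both have size $T$, and their product is positive. The phase of this interaction is
$$\Omega'-\Omega-N=-2\varphi+O(|T-t|^3/T^3),\qquad\varphi=c_*(T-t)^2/T^2,\quad c_*>0.$$
We normalize the two amplitudes by constants and remove a phase from each. The leading-order system near time $T$ is then
$$\dot z_1=i\varphi z_1+\zeta\gamma z_2,\qquad\dot z_2=-i\varphi z_2+\zeta\gamma z_1,\tag{5.2}$$
where $\gamma\approx\varepsilon T$ is a constant and $\zeta=g(y/\ell)$. The amplitudes $A_-$ satisfy the conjugate system. Put
$$\Gamma(t)=\int_0^t(\gamma^2-\varphi^2)_+^{1/2}ds,\qquad T-t_1=T^{2/3}\log^{C_3}T,$$
with $C_3$ a large constant. Then $\Gamma(t_1)=0$ and $\Gamma(T)\approx\log^3T$. On $[t_1,T]$, the powers of the logarithm in $\lessapprox$ may depend on $C_3$.

**Lemma 5.2.** *For constant $\zeta\in[0,1]$, the propagator of (5.2) on $[t_1,T]$ satisfies*
$$\|\mathcal G_\zeta(t,s)\|+\|\partial_\zeta\mathcal G_\zeta(t,s)\|\lessapprox e^{\Gamma(t)-\Gamma(s)}.$$
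*If $|z_1|\ge2|z_2|$, then $|(\mathcal G_1(T,t_1)z)_1|\gtrapprox e^{\Gamma(T)}|z_1|$.*

*Proof.* The variables $P_1=z_1+iz_2$ and $P_2=z_2+iz_1$ solve
$$\dot P_1=(\zeta\gamma+\varphi)P_2,\qquad\dot P_2=(\zeta\gamma-\varphi)P_1.$$
With $b=\gamma^{-1}(T-t_1)^{-2}$, use the energy
$$(|\zeta\gamma-\varphi|+b)|P_1|^2+(\zeta\gamma+\varphi+b)|P_2|^2.$$
Its weights are piecewise monotone and vary by a factor $\lessapprox1$. Apart from their derivatives, its growth rate is at most $2\dot\Gamma+C/(T-t_1)$. This bounds $\mathcal G_\zeta$. Duhamel's formula bounds $\partial_\zeta\mathcal G_\zeta$, since $\gamma(T-t_1)\lessapprox1$.

Let $\zeta=1$, and let $t_2$ be the time at which $\varphi=\gamma$. For positive solutions on $[t_2,T]$, we have $\frac d{dt}(P_1P_2)\ge2\dot\Gamma P_1P_2$. So $\|\mathcal G_1(T,t_2)\|\gtrsim e^{\Gamma(T)}$. The propagators have determinant one, so $\|\mathcal G_1(t_2,t_1)^{-1}\|\lessapprox1$. Hence $\|\mathcal G_1(T,t_1)\|\gtrapprox e^{\Gamma(T)}$.

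Finally, $\mathcal G_1\in SU(1,1)$, which implies $|(\mathcal G_1z)_1|\ge\frac12\|\mathcal G_1\|(|z_1|-|z_2|)$. ∎

### 5.2. The perturbation

Let $\mathsf a_0=T^{-2.6}e^{-\Gamma(T)}$, which is smaller than every power of $\nu$. Let $X^{\rm lin}$ be the real solution of the linearization of (1.1) at $F=0$ determined as follows. It has $q=0$, and it is supported on the labels $\pm(1,\eta_0,L)$ with $|\eta_0-\eta_*|\le1$. At time $t_1$ it has $A_-=0$ and $A_+=\mathsf a_0\psi_*(\eta_0-\eta_*)$, for a fixed non-negative bump $\psi_*$.

For these labels $\varpi\approx1$ on $[0,T]$. The linear flow is then bounded in both directions of time, and its derivatives in $\eta_0$ are polynomially bounded. We take
$$F_{\rm in}=F^b(0)+X^{\rm lin}(0),$$
so that $\|F_{\rm in}\|_{W^{s,1}}\le\nu^{5/9-\delta}$. Write $F=F^b+X$. All frequencies of $X$ have $l=jL$ with $j\in\mathbb Z$. Define
$$\mathsf d=|k|+|j|+\ell^{1/2}(|\eta_0-j\eta_*|-|j|)_+,\qquad\mathfrak m=\mathsf a_0e^{\Gamma(t)}\langle\mathsf d\rangle^{-n_0}e^{-(2-t/T)\mathsf d},$$
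with $n_0$ large in terms of $\delta$. The function $\mathsf d$ is even and subadditive, and (H1) holds.

We apply Section 3 to $X$, with the coefficients taken from $F^b$. We define the zone by $T^{\delta_0}=\ell^{1/4}$. We shall prove by a bootstrap that $Y\lessapprox1$ on $[0,T]$.

**Terms linear in $X$.** Zero modes with $|\eta|\le c|l|$ have $r\gtrsim\ell^{1/2}$, so they lie outside the zone. The last part of Lemma 3.2 therefore applies. The Fourier transform of $F^b$ has $L^1$ norm $O(\varepsilon)$ and supremum $O(\varepsilon\ell)$. The supremum is needed only to average $u_0$. Hence $\kappa\le T^{-1/100}$ for small $\delta$.

**Terms with several factors $X$.** For $t\le t_1$, these are smaller than required by every power of $\nu$. Let $t\geq t_1$, and put $\mathsf a=\mathsf a_0e^{\Gamma(t)}\le T^{-2.6}$. Take the factor with the largest $\mathsf d$ as the main factor. The other factors decay like $\langle\mathsf d\rangle^{-n_0}$. This absorbs polynomial losses, and also the cases in which some factor is a zero mode with $|\eta|\le c|l|$.

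In the zone we have
$$|k|\le\ell T^{1/2},\qquad W\lesssim\Lambda^{1/4},\qquad\mathsf u\lessapprox\min\{\Lambda^{1/4},\bar r^{-1/2}\}\lesssim T^{0.3}.$$
Each derivative, and also the operator $u\partial_x$, costs at most $\Lambda$. On the smaller factor a derivative costs at most $T$. The weight $\mathsf q$ changes by a factor $\lessapprox T^{1/2}$. The quadratic terms therefore obey
$$W|(3.2)|\lessapprox\mathsf a\Lambda^{5/4}T^{0.3}\lessapprox\mathsf aT^{2.55}r,\qquad\frac{|U\cdot\nabla Q|}{\mathsf q}\lessapprox\mathsf a\Lambda T^{1/2}\lessapprox\mathsf aT^{2.5}r,\qquad|\mathcal V|\lessapprox\mathsf aT^{2.3}r.$$
The viscous commutators are smaller. Each further factor costs $\varepsilon\Lambda\le1$ or $\mathsf a\Lambda T^{0.3}\le1$.

The terms in Lemma 3.3(i) are $\lessapprox\mathsf a\ell T^{2.3}$. For the term containing $h\omega_2$, use $|\omega_2|\lessapprox(\langle k,l\rangle+T)T^{0.3}$. If $l\ne0$, then $\langle k,l\rangle\gtrsim T$. If $l=0$, then $|\eta|/\langle k\rangle\lesssim\ell T$.

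Thus Lemmas 3.3, 3.4 and 3.6 and Proposition 3.7 remain valid, with $\kappa\le T^{-1/100}$.

**The wave interaction.** Let $D=T^{1/3}\ell^{1/4}$. If $\mathsf d\ge D/2$, then (3.5) and (3.9) give a contribution $\lessapprox\varepsilon T^2/D\lessapprox\ell^{-1/4}$ to $\mathcal Z$. These modes vanish initially, so they satisfy
$$\|X\|_\xi\lessapprox\ell^{-1/4}Y\mathfrak m.\tag{5.3}$$

Now let $\mathsf d\le D$. By reality we may take $j\ge0$. If $j=0$, then $|\Phi|\ge N$. If $j\ge1$, then $\eta_0/l=p_*+o(1)$ and $t/l\le\tau_*/j$. The only phase that can be small is $\pm N(\Psi-1)$, with $\Psi$ as in Lemma 5.1.

Apart from the two pairs described by (5.2), we thus have $|\dot\Phi|\gtrsim1/l$ wherever $\Phi$ is small. Lemma 3.4 with $\sigma=T^{-0.6}$ bounds these contributions by
$$\varepsilon T\big(\sigma^{-1}+\sigma T+\min\{\sigma l,T^3/l^2\}\big)\lessapprox T^{-1/15}.$$

For the two exceptional pairs, $|\eta_0-\eta_*|\lesssim T^{1/3}\ell^{-1/4}$. Hence $|\Phi|\gtrsim(T-t)^2/T^2$ for $(1-c)T\le t\le t_1$. Lemma 3.4 with $\sigma=\mu$ bounds their contribution up to time $t_1$ by
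$$|\log\nu|^C\,T^{2/3}/(T-t_1),$$
with $C$ independent of $C_3$. This is $o(1)$ once $C_3$ is large.

Proposition 3.7 now gives $Y\lesssim1$ on $[0,t_1]$. Its proof, applied to $X-X^{\rm lin}$, gives
$$[X-X^{\rm lin}](t_1)=o(1)\,\mathfrak m(t_1).\tag{5.4}$$

### 5.3. Growth on $[t_1,T]$

On this interval, Proposition 3.7 controls every mode except the exceptional pairs. For one such pair, cut the amplitudes of $F^\sharp$ off to $\mathsf d\le D$. Subtract the parts of $Z$, started at $t_1$, that come from the other interactions. Let $z(t,\eta_0)$ be the resulting normalized amplitudes.

They solve (5.2), where $\zeta$ acts by multiplication by $g(y/\ell)$, with an error $e$ satisfying
$$\int_{t_1}^T\sup_{\eta_0}\frac{|e|}{\mathfrak m}\,dt\lessapprox\ell^{-1/4}Y.\tag{5.5}$$
Indeed, the errors are of the following kinds.

- Freezing $\eta_0$ in the phase costs $T^{-2/3}\ell^{-1/4}$ per unit time.
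- The cutoff costs $\gamma\ell^{-1/4}$ by (5.3), and the subtracted terms cost $\gamma T^{-1/15}$.
- The cubic term of the phase, the variation of the symbols, and viscosity each cost $\lessapprox1/T$.
- The same is true of the terms $\beta$ in (2.2) and in Lemma 3.3, because $p_*/\tau_*$ is not an integer.

The length of the interval is $\lessapprox T^{2/3}$, so (5.5) follows.

The propagator of this system is multiplication by $\mathcal G_{g(y/\ell)}$. In Fourier variables, it is convolution with a measure. The mass of this measure does not depend on $\ell$. It is at most
$$C\|\mathcal G_0\|+C\|\mathcal G_{g(\cdot)}-\mathcal G_0\|_{H^1_y}\lessapprox e^{\Gamma(t)-\Gamma(s)},$$
by Lemma 5.2. Conjugating by the $\eta_0$-dependence of $\mathfrak m(t)$ changes convolution with $\widehat{g(\cdot/\ell)}$ by $O(\ell^{-1/2})$. So the same bound holds in the weighted supremum norm. Duhamel's formula gives
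$$|z(t)-\mathcal G_{g(y/\ell)}(t,t_1)z(t_1)|\lessapprox\ell^{-1/4}Y\mathfrak m(t).\tag{5.6}$$
For these modes, $[X]\approx|A_+|+|A_-|+|q|/\langle k,l\rangle$. Hence $Y\lessapprox1+\ell^{-1/4}Y$, which closes the bootstrap.

We now integrate (5.6) in $\eta_0$, for the pair $A_+$. This amounts to evaluating at $y=0$, where $\zeta=1$. By (5.4), $|\int z_1(t_1)|\approx\mathsf a_0$ and $\int z_2(t_1)=o(\mathsf a_0)$. Lemma 5.2 therefore yields
$$\Big|\int A_+(T,1,\eta_0,L)\,d\eta_0\Big|\gtrapprox\mathsf a_0e^{\Gamma(T)}=T^{-2.6}.$$
The region $|\eta_0-\eta_*|>2$ contributes a negligible amount, by the choice of $\mathfrak m$. So $A_+(T)$ has $L^2$ norm $\gtrapprox T^{-2.6}$ on $|\eta_0-\eta_*|\le2$.

At these frequencies, $v=\frac{iL}{2R}(A_+-A_-)$, up to a relative error $T^{-c}$. On an interval of bounded length, $A_+$ and $A_-$ rotate in opposite directions with frequency $\approx1$. Averaging $|v|^2$ over one period, we find a time $t\in[T-C,T]$ at which the part of $v_{\neq}$ with $l=L$ has $L^2$ norm $\gtrapprox T^{-2.6}$. Since $2.6/3<7/8$ and $L\ge\nu^{-1/3}$, Theorem 1.2 follows. ∎
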